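\documentclass[12pt]{article}
\usepackage[a4paper,textwidth=450pt,textheight=675pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\FF{\mathbb F}
\newcommand\KK{\mathbb K}
\newcommand\LL{\mathbb L}
\newcommand\bS{\mathbb S}
\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\F{\mathcal F}
\newcommand\U{\mathcal U}
\newcommand\W{\mathcal W}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\bv{{\bf v}}
\newcommand\se{\mathsf e}
\newcommand\sff{\mathsf f}
\newcommand\eps{\varepsilon}
\newcommand\ch{\operatorname{ch}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\IC{\operatorname{IC}}

\newtheorem{theorem}{Theorem}[section]
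\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Cohomology of moduli spaces of sheaves on toric surfaces as a module over W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The localized equivariant cohomology of the moduli spaces of rank $r$ stable sheaves on a smooth projective toric surface is a module over a tensor product of W-algebras of $\mathfrak{gl}_r$, one for each fixed point. Its character is the generating function of Euler characteristics. We determine the structure of this module for \emph{any} toric surface, polarization, rank and first Chern class with coprime rank and degree. It is a direct sum of pairwise non-isomorphic indecomposable modules of finite length, one for each moduli space of stable configurations of flags. Each summand has simple head and socle, and its endomorphism algebra is the cohomology ring of the configuration space. The composition multiplicities are the dimensions of the intersection cohomology of incidence loci. This gives a formula for the generating function without cancellations. It also exhibits Klyachko's Hurwitz class numbers as dimensions of spaces of primary vectors.
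\end{abstract}

\section{Introduction}

The generating function of Euler characteristics of Hilbert schemes of points on a surface is the character of a Fock space. Vafa and Witten pointed this out in their work on S-duality \cite{VW}. Nakajima and Grojnowski explained it by showing that the cohomology of the Hilbert schemes \emph{is} a Fock space \cite{Nak1,Gro}. In higher rank the Heisenberg algebra still acts \cite{Bar}, but it is too small, and its role is taken over by the W-algebra of $\mathfrak{gl}_r$ \cite{AGT}. For framed sheaves on the plane, the localized equivariant cohomology is a single Verma module, by Schiffmann--Vasserot and Maulik--Okounkov \cite{SV,MO}. We answer the corresponding question on compact toric surfaces: which representation has the Vafa--Witten generating function as its character?

Let $S$ be a smooth projective toric surface\footnote{All varieties are over $\C$.} with torus $T$, fixed points $p_1,\ldots,p_l$ and polarization $H$. Fix $r>0$ and $c_1\in H^2(S,\Z)$ with $\gcd(r,c_1\cdot H)=1$. Let $\M_n$ be the moduli space of $\mu$-stable torsion free sheaves of rank $r$ with Chern classes $c_1$ and $c_2=n$. Let $\N_n\subset\M_n$ be the open subset of locally free sheaves. Building on work of Klyachko \cite{Kly1}, Kool \cite{Koo2} expressed
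\begin{equation}\label{genfun}
\sum_n e(\M_n)\,q^n
\end{equation}
in terms of Euler characteristics of non-compact spaces of stable configurations of flags. These Euler characteristics can be negative. We study the vector space whose graded dimension is (\ref{genfun}), namely
\[
\cH=\bigoplus_n\cH_n,\qquad \cH_n=H^*_T(\M_n)\otimes_{H^*_T(pt)}\KK,
\]
where $\KK$ is the fraction field of $H_T^*(pt,\C)$. Hecke modifications at $p_i$ give an action of a W-algebra\footnote{We use the W-algebra in the presentation of \cite{SV}; see Definition \ref{defW}.} $\W_i$ on $\cH$. Hence $\cH$ is a module over $\W=\W_1\otimes\cdots\otimes\W_l$.

A $T$-equivariant locally free sheaf is given by $l$ flags in $\C^r$ together with the integers $\bv$ at which they jump. For each $\bv$, the stable configurations of flags form a smooth projective variety $Q_\bv$. Prescribing the relative positions of adjacent flags and taking closures gives finitely many subvarieties $Q_\psi\subset Q_\bv$. Our main result (Theorem \ref{main}) says the following.
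\begin{enumerate}
\item[(1)] $\cH=\bigoplus_\bv\cH_\bv$, with one indecomposable summand for each non-empty $Q_\bv$. Each summand has finite length, a unique simple quotient and a unique simple submodule. Different summands have no composition factor in common.
\item[(2)] $\End_\W(\cH_\bv)\cong H^*(Q_\bv,\KK)$ as algebras.
\item[(3)] The composition factors of $\cH$ are simple highest weight modules $L(\psi)$, and $L(\psi)$ occurs with multiplicity $\dim IH^*(Q_\psi)$.
\item[(4)] The space of primary vectors in $\cH_n$ is dual to the Chow group of $\N_n^T$.
\end{enumerate}
Thus (\ref{genfun}) is a sum of irreducible characters with explicit positive coefficients (Corollary \ref{positive}). In contrast to the framed case, $\cH$ is usually not semisimple: $\cH_\bv$ is simple only when $Q_\bv$ is a point. For rank 2 on $\PP^2$ this always happens, and the summands are counted by Hurwitz class numbers. We do not treat strictly semistable sheaves, and we do not derive modular properties of (\ref{genfun}) from this description.

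Section 2 recalls the description of the fixed locus and constructs the action of $\W$. Section 3 contains the proof of the main theorem. Its two main ingredients are the decomposition theorem for the maps from the components of $\M_n^T$ to the spaces $Q_\bv$, and the observation that $Q_\bv$ is itself a fixed component, from which all other components lying over it can be reached by projective bundles. In Section 4 we work out rank 2 on $\PP^2$ and on Hirzebruch surfaces, change of polarization, and rank 3 on $\PP^2$.

The closest earlier work is the following. Negu\c t \cite{Neg1,Neg2} and Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} constructed W-algebra actions for projective surfaces. The operators and residue formulae of Section 2 are theirs, and our contribution is the structure of the module. The appearance of one chiral algebra for each fixed point of a compact toric surface was predicted by Bershtein, Bonelli, Ronzani and Tanzini \cite{BBRT}; see also Feigin and Gukov \cite{FG}. Our use of the decomposition theorem follows Ginzburg \cite[Ch.~8]{CG} and Nakajima \cite{Nak2}, and Proposition \ref{boundary} adapts an induction from \cite{Nak2}. A related use of zastava spaces appears in \cite{BFN}. Statement (2) and Proposition \ref{wall} are modelled on Soergel's theorems for category $\cO$ \cite{Soe}. For closed formulae for (\ref{genfun}) and its mock modularity, see \cite{Man} and the survey \cite{GKMT}. \\

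\noindent\textbf{Notation.} Unless stated otherwise, (co)homology and Chow groups $A_*$ have coefficients in $\KK$. For a Laurent series $g$ in $z^{-1}$, we write $[z^{-1}]g$ for the coefficient of $z^{-1}$. Restrictions of sheaves to $p_i$ are derived restrictions.

\section{Sheaves on toric surfaces and Hecke operators}

Since $-K_S$ is effective and non-zero, we have $K_S\cdot H<0$. So $\Ext^2(\F,\F')=0$ for all $\F,\F'\in\M_n$. By the coprimality assumption, $\M_n$ is smooth and projective.

\subsection{Equivariant sheaves and fixed loci}

We use Klyachko's description of equivariant sheaves with the conventions of \cite[Sect.~2, 3]{Koo2}. Number the toric divisors $D_1,\ldots,D_l$ cyclically, with $p_i=D_i\cap D_{i+1}$. The invariant affine chart around $p_i$ has coordinates $x,y$, which are characters of $T$. Their first Chern classes are denoted by $\eps_1,\eps_2\in H^2_T(pt)$, and $\eps=\eps_1+\eps_2$. We suppress their dependence on $i$.

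An equivariant torsion free sheaf $\F$ of rank $r$ is given on this chart by its weight spaces $F^i(m)\subset\C^r$, $m=(a,b)\in\Z^2$. They increase with $a$ and $b$, vanish if $a\ll0$ or $b\ll0$, and exhaust $\C^r$. The charts are glued along the flags
\[
V^i(a)=F^i(a,\infty)=F^{i-1}(\infty,a).
\]
The double dual $\F^{**}$ has weight spaces $V^i(a)\cap V^{i+1}(b)$. The \emph{characteristic function} of $\F$ is $\chi=(\dim F^i(m))_{i,m}$, and its \emph{type} is $\bv=(\dim V^i(a))_{i,a}$. We remove the freedom of twisting by a character by requiring the first jumps of $V^1$ and $V^2$ to occur at $0$.

Fix $i$ and drop it from the notation. Put $m^-=m-(1,1)$ and
\begin{align*}
[F](m)&=F(m)-F(m-(1,0))-F(m-(0,1))+F(m^-),\\
G(m)&=F(m)\big/\big(F(m-(1,0))+F(m-(0,1))\big),\\
s_m&=\dim\big(F(m+(1,0))\cap F(m+(0,1))\big)-\dim F(m).
\end{align*}
By the Koszul complex, $G(m)$ is the weight $m$ part of $\Tor_0(\F,\cO_{p_i})$, and $s_{m^-}$ is the dimension of the weight $m$ part of $\Tor_1(\F,\cO_{p_i})$. Hence $\F$ is locally free at $p_i$ if and only if all $s_m$ vanish, and
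\begin{equation}\label{rankG}
\dim G(m)=\dim[F](m)+s_{m^-}.
\end{equation}

\noindent\emph{Fixed loci.} By \cite[Cor.~4.10]{Koo1}, we have $\coprod_n\M_n^T=\coprod_\chi\M_\chi$, where $\M_\chi$ is the moduli space of stable equivariant sheaves with characteristic function $\chi$. Each $\M_\chi$ is smooth and projective. We write $c_2(\chi)$ for the second Chern class and $\N_\chi\subset\M_\chi$ for the open subset of locally free sheaves. We call $\chi$ \emph{reflexive} if $\N_\chi\neq\varnothing$. \\

\noindent\emph{Configuration spaces.} A sheaf is $\mu$-(semi)stable if and only if its double dual is. For an equivariant sheaf this is equivalent to GIT (semi)stability of the flags $(V^1,\ldots,V^l)$, for an explicit linearization depending on $\bv$ and $H$ \cite[Sect.~3.2]{Koo2}. Let $\bv$ be a type with first Chern class $c_1$. Let $R_\bv$ be the stable locus in the corresponding product of flag varieties, and put
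\[
Q_\bv=R_\bv/\mathrm{PGL}(r,\C).
\]
There are no strictly semistable points and the action on $R_\bv$ is free. So $Q_\bv$ is either empty or smooth, projective and irreducible.\footnote{It is non-empty exactly when there are Hermitian matrices with scalar sum, the $i$th of which has as eigenvalues the jumps of $V^i$ multiplied by $H\cdot D_i$. This is decided by Horn's inequalities \cite{Kly2,KT}.} From now on we only consider types with $Q_\bv\neq\varnothing$.

For $\chi$ of type $\bv$, passing to the flags defines a projective morphism
\[
\pi_\chi:\M_\chi\longrightarrow Q_\bv .
\]
A point $t\in Q_\bv$ corresponds to a locally free sheaf $\F_t$. The fibre $\pi_\chi^{-1}(t)$ parametrizes the equivariant subsheaves of $\F_t$ with characteristic function $\chi$.

\begin{definition}
For a reflexive $\psi$ of type $\bv$, put $Q_\psi=\pi_\psi(\M_\psi)$. The points $t$ for which $\F_t$ has characteristic function $\psi$ form an open subset $Q^\circ_\psi=\pi_\psi(\N_\psi)$ of $Q_\psi$, over which $\pi_\psi$ is bijective. The finitely many $Q_\psi^\circ$ partition $Q_\bv$ according to the dimensions of $V^i(a)\cap V^{i+1}(b)$. We write $\psi_\bv$ for the reflexive function with $Q_{\psi_\bv}=Q_\bv$. \hfill$\oslash$
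\end{definition}

\subsection{Tautological classes}

There is a universal sheaf $\U$ on $\M_n\times S$. It is obtained from the universal sheaf on the moduli stack by twisting with the determinant line bundle of a class in $K(S)$ \cite[Sect.~4.6]{HL}. Such classes lift to $K_T(S)$, so we can take $\U$ to be $T$-equivariant. Over $\M_\chi$, the weight spaces $F^i(m)$ form vector bundles.

We always compute Chern classes of $\U$, and of its subquotients and weight spaces, after formally twisting by $\det(\U|_{p_1})^{-1/r}$. They are then independent of the choice of $\U$. Put
\[
\kappa^i=\ch^T(\U|_{p_i})=r+\kappa^i_1+\kappa^i_2+\cdots,\qquad \bS=\KK[\kappa_1,\kappa_2,\ldots].
\]
Multiplication by the $\kappa^i_j$ makes $\cH$ a module over $\bS^{\otimes l}$. Restriction to the fixed locus identifies $\cH$ with $\bigoplus_\chi H^*(\M_\chi)$. We call $H^*(\M_\chi)$ the \emph{weight space} of weight $\chi$.

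\begin{proposition}\label{taut}
\begin{enumerate}
\item[(i)] The map $\bS^{\otimes l}\to\cH_n$ is surjective.
\item[(ii)] The weight spaces are the joint generalized eigenspaces of $\bS^{\otimes l}$ on $\cH$.
\item[(iii)] Each non-empty $\M_\chi$ is irreducible, and $A_*(\M_\chi)\to H_*(\M_\chi)$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $d=\dim\M_n$. As $\Ext^2$ vanishes, the class of the diagonal of $\M_n$ is the $d$th Chern class of minus the relative Ext complex of the two universal sheaves \cite{ES,Bea}. This $K$-theory class has rank $d-1$, so its $d$th Chern class is unchanged by our formal twists. By Riemann--Roch, the K\"unneth components of $\ch(\U)$ therefore generate $H^*(\M_n)$. Since $\M_n$ is equivariantly formal, their equivariant lifts generate $H_T^*(\M_n)$. By localization on $S$, these lifts are $\KK$-linear combinations of the $\kappa^i_j$. This proves (i).

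On $\M_\chi$ we have $\U|_{p_i}=\sum_m[F^i](m)$, where the $m$th term has weight $m$. Modulo nilpotent classes,
\begin{equation}\label{eigen}
\kappa^i\equiv\exp(-\theta)\sum_{a,b}\dim[F^i](a,b)\,\exp(a\eps_1+b\eps_2),
\end{equation}
where $\theta\in H^2_T(pt)$ comes from the twist and is independent of $i$. Distinct exponentials are linearly independent. So the eigenvalues determine $\chi$ up to a common translation, which is fixed by our normalization of $V^1,V^2$. This proves (ii).

By (i) and (ii), the ring $H^*(\M_\chi)$ is local. So the smooth variety $\M_\chi$ is connected. The formula for the diagonal shows that the rational Chow motive of $\M_n$ is a sum of Tate motives. A twist of the motive of $\M_\chi$ is a direct summand of it \cite{Bro}, which gives the last claim.
\end{proof}

In particular, $Q_\psi$ is irreducible and is the closure of $Q_\psi^\circ$.

\subsection{Hecke operators}

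Fix $p=p_i$ and write $\kappa=\kappa^i$. Let $Z$ be the space of inclusions $\F'\subset\F$ with $\F/\F'\cong\cO_p$. It has projections
\[
\M_n\stackrel{\rho_-}{\longleftarrow}Z\stackrel{\rho_+}{\longrightarrow}\M_{n+1},\qquad \rho_-(\F'\subset\F)=\F,\quad\rho_+(\F'\subset\F)=\F'.
\]
Let $\cL$ be the line bundle with fibre $\F/\F'$, and let $z=c_1^T(\cL)$. Primes refer to the universal sheaf of $\M_{n+1}$. A modification at a point does not change the determinant. So the formal twists on the two sides agree, and on $Z$ we have
\begin{equation}\label{change}
\kappa'=\kappa-\exp(z)\Delta,\qquad\Delta=(1-\exp\eps_1)(1-\exp\eps_2).
\end{equation}

Choose an equivariant locally free resolution of $\U$ of length one, and let $\phi:E_1\to E_0$ be its restriction to $p$. We use the two descriptions of $Z$ from \cite[Sect.~2]{Neg1}. Via $\rho_-$, it is the zero locus of $E_1\to\cL$ in the bundle of one-dimensional quotients $\cL$ of $E_0$. Via $\rho_+$, it is the zero locus of $\cL\otimes xy\to E_0'$ in the bundle of lines $\cL\otimes xy\subset E_1'$.

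Both zero loci are transverse, so $Z$ is smooth. To see this, it suffices to show that the derivative of $\phi$,
\[
\Ext^1(\F,\F)\longrightarrow\mathcal Ext^1(\F,\F)_p\longrightarrow\Hom\big(\Tor_1(\F,\cO_p),\Tor_0(\F,\cO_p)\big),
\]
is surjective at each $\F$. The first map is surjective because $H^2(\mathcal End\,\F)=H^2(\mathcal End\,\F^{**})=0$. The second is surjective because the matrix of a minimal local resolution can be perturbed arbitrarily. The relative tangent classes of $\rho_\pm$ are
\begin{equation}\label{tangent}
T_-=\Hom(\U|_p,\cL)-1,\qquad T_+=-\Hom(\cL\otimes xy,\U'|_p)-1 .
\end{equation}

\begin{definition}
For $k\geq0$, the \emph{Hecke operators} at $p_i$ are
\[
\se^i_k(\alpha)=\rho_{+*}(z^k\rho_-^*\alpha),\qquad \sff^i_k(\alpha)=\rho_{-*}(z^k\rho_+^*\alpha).
\]
They are adjoint for the Poincar\'e pairing on $\cH$. A vector is \emph{primary} if it is annihilated by all $\sff_k^i$. \hfill$\oslash$
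\end{definition}

Let $c(z)=\sum_j(-1)^jc_j(\U|_p)z^{r-j}$. We regard its coefficients as elements of $\bS$. The push-forward formula for projective bundles and (\ref{change}) give, for $\varphi\in\bS$,
\begin{equation}\label{residue}
\begin{split}
\se_k\,\varphi(\kappa)&=(-1)^{r-1}[z^{-1}]\ z^k\,\varphi(\kappa+\exp(z)\Delta)\,c(z+\eps),\\
\sff_k\,\varphi(\kappa)&=[z^{-1}]\ z^k\,\varphi(\kappa-\exp(z)\Delta)\,c(z)^{-1}.
\end{split}
\end{equation}
These formulae are independent of $n$, and remain valid when one of the two moduli spaces is empty. They define operators on $\bS$ itself. The operators at $p_i$ are linear over the classes $\kappa^j$ with $j\neq i$. By Proposition \ref{taut}(i), operators at different fixed points therefore commute.

We need two relations. First, by (\ref{change}), $[\kappa_j,\se_k]$ is a $\KK$-linear combination of the $\se_{k'}$, and likewise for $\sff_k$. In particular $[\kappa_2,\se_k]=-\eps_1\eps_2\se_k$. Second,
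\begin{equation}\label{commutator}
[\se_k,\sff_{k'}]=(-1)^r\,\frac{\eps_1\eps_2}{\eps}\,[z^{-1}]\ z^{k+k'}\frac{c(z+\eps)}{c(z)}\ \in\ \bS .
\end{equation}
Indeed, both $\se_k\sff_{k'}\varphi$ and $\sff_{k'}\se_k\varphi$ are the coefficient of $z^{-1}w^{-1}$ in
\[
(-1)^{r-1}z^kw^{k'}\,\varphi\big(\kappa+\exp(z)\Delta-\exp(w)\Delta\big)\,\frac{c(z+\eps)}{c(w)}\cdot\frac{(z-w+\eps_1)(z-w+\eps_2)}{(z-w)(z-w+\eps)},
\]
expanded for $|w|\gg|z|$ and $|z|\gg|w|$ respectively. The difference comes from the residues at $w=z$ and $w=z+\eps$. The first gives (\ref{commutator}). The second is a polynomial in $z$ and contributes nothing.

\subsection{The action of the W-algebras}

Let $\M(r,n)$ be the moduli space of rank $r$ torsion free sheaves on $\PP^2$ with $c_2=n$, framed along the line at infinity \cite{NY}. It carries an action of $T\times D$. Here $T$ acts on $\C^2$ as on the chart around $p_i$, and $D=(\C^*)^r$ acts on the framing with equivariant parameters $a_1,\ldots,a_r$. The fixed points are the direct sums $I_1\oplus\cdots\oplus I_r$ of monomial ideals of finite colength. Let $\LL$ be the sum over $n$ of the localized $T\times D$-equivariant cohomology groups.

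The constructions of Section 2.3 apply with $p$ the origin and $\kappa=\ch(\U|_p)$, without any twist, and (\ref{residue}) holds. The values of $\kappa$ at the fixed points are
\begin{equation}\label{values}
\sum_{\alpha=1}^r\exp(a_\alpha)\ch^T(I_\alpha|_p).
\end{equation}
They are pairwise distinct, so the classes $\varphi(\kappa)$ span $\LL$ over $\KK(a_1,\ldots,a_r)$.

\begin{definition}\label{defW}
Let $\W_i$ be the $\KK$-algebra of operators on $\LL$ generated by the $\se_k$, $\sff_k$ and $\kappa_j$. Let $\W=\W_1\otimes_\KK\cdots\otimes_\KK\W_l$. \hfill$\oslash$
\end{definition}

After extension of scalars, $\W_i$ is the algebra $\mathbf{SH}^{(r)}$ of Schiffmann and Vasserot. They embed it with dense image in the current algebra of the W-algebra of $\mathfrak{gl}_r$ at level $-r-\eps_2/\eps_1$, and they identify $\LL$ with a Verma module \cite{SV}. This explains the terminology; our proofs only use Definition \ref{defW}.

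\begin{proposition}
The operators $\se^i_k,\sff^i_k,\kappa^i_j$ make $\cH$ a $\W$-module.
\end{proposition}
\begin{proof}
We must show that the relations of $\W_i$ hold on $\cH$. Let $I\subset\bS$ be the ideal of polynomials vanishing at all values (\ref{values}). Suppose a noncommutative polynomial in the generators is zero on $\LL$. Its homogeneous components for the grading by $n$ are then zero on $\LL$, so it maps $\bS$ into $I$. By Proposition \ref{taut}(i), it suffices to prove that $\varphi(\kappa^i)=0$ in $H^*(\M_\chi)$ for all $\varphi\in I$ and all $\chi$. The ideal $I$ is invariant under a simultaneous shift of the $a_\alpha$, so we may ignore the formal twist.

Let $Y$ be the projective scheme of increasing families of subspaces $F(m)\subset\C^r$, $m\in\Z^2$, with the dimensions prescribed by $\chi$ at $p_i$. We claim $Y$ is smooth. A point of $Y$ over an Artin ring $A$ is an $A$-flat graded $A[x,y]$-module with torsion free closed fibre, together with a basis of $F(\infty,\infty)$. Such a module has a graded free resolution of length one. Lifting its matrix and the basis lifts the point along any surjection $A'\to A$ of Artin rings.

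Consequently $H^*_{\mathrm{GL}(r,\C)}(Y)$ injects into $H^*_D(Y^D)$. The class $\kappa^i$ on $\M_\chi$ is pulled back from $[Y/\mathrm{GL}(r,\C)]$. A point of $Y^D$ is a direct sum of monomial ideals twisted by characters of $T$. The value of $\kappa^i$ there is of the form (\ref{values}), with the $a_\alpha$ shifted by these characters. So $\varphi(\kappa^i)$ vanishes on $Y^D$, and hence on $\M_\chi$.
\end{proof}

\noindent\emph{Highest weight modules.} Consider a non-zero $\W$-module generated by a primary vector on which the $\kappa^i$ act by the eigenvalues (\ref{eigen}) of some $\psi$. By the relations above, it is spanned by words in the $\se^i_k$ applied to this vector. It is graded by the eigenvalues of the $\kappa_2^i$, and the generator spans its graded piece. Applying this to the universal such module shows that there is at most one simple module of this kind. We denote it by $L(\psi)$. It is a tensor product of simple highest weight modules over the $\W_i$.

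\section{The structure of the module}

Hecke modifications do not change the flags. Hence
\[
\cH=\bigoplus_\bv\cH_\bv,\qquad\cH_\bv=\bigoplus_{\chi\ \mathrm{of\ type}\ \bv}H^*(\M_\chi),
\]
is a decomposition into $\W$-modules, orthogonal for the Poincar\'e pairing. By Proposition \ref{taut}(ii), every subquotient of $\cH$ is the direct sum of its weight spaces. For such a subquotient $L$ we put $\ch L=\sum_\chi\dim L_\chi\,q^{c_2(\chi)}$. In this section we fix $\bv$.

\subsection{Hecke operators on the fixed locus}

Fix $i$. The locus $Z^T$ is the disjoint union of smooth varieties $Z_{\chi,m}$. A point of $Z_{\chi,m}$ is a point of $\M_\chi$ together with a one-dimensional quotient of $G(m)$. This variety maps to $\M_\chi$ and to $\M_{\chi'}$, where $\chi'=\chi-\delta_m$ is obtained by lowering $\dim F^i(m)$ by one. The two maps commute with the projections to $Q_\bv$.

By the localization formula, the components of the Hecke operators between these two weight spaces are
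\begin{equation}\label{local}
\se_k(\alpha)=\rho_{+*}(z^ku_+\,\rho_-^*\alpha),\qquad\sff_k(\alpha)=\rho_{-*}(z^ku_-\,\rho_+^*\alpha).
\end{equation}
Here $\rho_\pm$ now denote the maps from $Z_{\chi,m}$, and $u_\pm$ is the inverse of the Euler class of the moving part of $T_\pm$. If $\nu_\chi$ is the equivariant Euler class of the normal bundle of $\M_\chi$, then
\begin{equation}\label{units}
u_+\,\rho_-^*\nu_\chi=u_-\,\rho_+^*\nu_{\chi'}.
\end{equation}

On $Z_{\chi,m}$ the weight spaces of $\F$ and $\F'$ agree, except that $F(m)=F'(m)+\cL$ in $K$-theory. By (\ref{tangent}), $u_\pm$ and $u_\pm^{-1}$ are therefore polynomials in $z$ whose coefficients are pulled back from $\M_\chi$. They are also polynomials in $z$ whose coefficients are pulled back from $\M_{\chi'}$. In both cases the coefficients are polynomials in Chern classes, and they can be absorbed into $\alpha$. We conclude:
\begin{equation}\label{absorb}
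\textit{the span of the images of the maps (\ref{local}), $k\geq0$, is unchanged if $u_\pm$ is omitted.}
\end{equation}

Let $B\subset Q_\bv$ be a closed subvariety and put $\Lambda_\chi=\pi_\chi^{-1}(B)$. The formulae (\ref{local}) also define operators on $\bigoplus_\chi A_*(\Lambda_\chi)$ and $\bigoplus_\chi H_*(\Lambda_\chi)$. Here $\rho_\pm^*$ is the refined Gysin pull-back along a morphism of smooth varieties. These operators commute with the cycle map, and (\ref{absorb}) still holds. Let $J_\chi\subset A_*(\Lambda_\chi)$ be the span of the images of all components of all $\se^i_k$.

\begin{proposition}\label{boundary}
$J_\chi$ is the image of $A_*(\Lambda_\chi\setminus\N_\chi)\to A_*(\Lambda_\chi)$.
\end{proposition}
\begin{proof}
No sheaf in the image of $\rho_+$ is locally free, which gives one inclusion.

For the other, fix $i$ and let $Y_{m,s}\subset\Lambda_\chi$ be the closed subset where $s_m\geq s$. The set $\Lambda_\chi\setminus\N_\chi$ is the union of the $Y_{m,1}$ over all $i$ and $m$. Only finitely many $Y_{m,s}$ with $s\geq1$ are non-empty. By induction, it suffices to show for $s\geq 1$ that every class supported on $Y_{m,s}$ is congruent modulo $J_\chi$ to a class supported on $Y_{m,s+1}\cup Y_{m^-,1}$.

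Let $Y^\circ\subset Y_{m,s}$ be the open subset where $s_m=s$ and $s_{m^-}=0$. Let $\Lambda^\circ\subset\Lambda_{\chi+s\delta_m}$ be the open subset where $s_m=s_{m^-}=0$. Changing $F(m)$ affects neither $s_{m^-}$ nor the space $F(m+(1,0))\cap F(m+(0,1))$. By (\ref{rankG}), $G(m)$ is a vector bundle wherever $s_{m^-}=0$, and there $\rho_-$ is a projective bundle. Enlarging $F(m)$ to $F(m+(1,0))\cap F(m+(0,1))$ defines a map $Y^\circ\to\Lambda^\circ$. With reduced structures, it is the Grassmann bundle of $s$-dimensional quotients of $G(m)$.

Consider the tower of $s$ projective bundles over $\Lambda^\circ$ in which $F(m)$ is lowered one dimension at a time. It is a complete flag bundle over $Y^\circ$. Hence $A_*(Y^\circ)$ is spanned by push-forwards of classes $z_1^{k_1}\cdots z_s^{k_s}\cap\beta$. Here the $z_j$ are the tautological classes of the tower and $\beta$ is pulled back from $A_*(\Lambda^\circ)$.

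Extend $\beta$ to a class on $\Lambda_{\chi+s\delta_m}$, and apply the $s$ operators $\rho_{+*}z^{k_j}\rho_-^*$ at $m$ in succession. The result lies in $J_\chi$ by (\ref{absorb}). It is the push-forward of a class on $Y_{m,s}$, since the composite correspondence maps into $Y_{m,s}$. Over $Y^\circ$, this correspondence is exactly the tower above. So the restriction of our class to $Y^\circ$ is the push-forward of $z_1^{k_1}\cdots z_s^{k_s}\cap\beta$. The excision sequence for $Y^\circ\subset Y_{m,s}$ finishes the proof.
\end{proof}

We will apply this with $B=Q_\bv$ and with $B$ a point.

\begin{proposition}\label{fibre}
Let $t\in Q^\circ_\psi$ and $\Lambda_\chi=\pi_\chi^{-1}(t)$. Then $\bigoplus_\chi H_*(\Lambda_\chi)$ is generated by the one-dimensional space $H_*(\Lambda_\psi)$ under the components of the $\se_k^i$. Moreover
\[
\sum_\chi\dim H_*(\Lambda_\chi)\,q^{c_2(\chi)}=\frac{q^{c_2(\psi)}}{\prod_{k=1}^\infty(1-q^k)^{rl}} .
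\]
\end{proposition}
\begin{proof}
The punctual Quot scheme of length $n$ quotients of $\cO^{\oplus r}$ is the fibre over the origin of the projective morphism from $\M(r,n)$ to the Uhlenbeck space \cite{NY}. Choose a generic cocharacter of $T\times D$ which contracts the Uhlenbeck space to the origin. The Quot scheme consists of the points which have a limit in the opposite direction. So it is paved by Bia\l ynicki-Birula cells of $\M(r,n)$, one for each $r$-tuple of partitions of total size $n$. Each cell is equivariantly isomorphic to a representation of $T\times D$. Hence the fixed locus of any subtorus is paved by the same number of affine spaces.

On each chart, $\F_t$ is a sum of equivariant line bundles. So $\coprod_\chi\Lambda_\chi$ is a product of $l$ such fixed loci, taken over all lengths. This proves the formula, and shows that $H_*(\Lambda_\chi)$ is spanned by algebraic cycles.

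The space $\Lambda_\psi$ is a point. For $\chi\neq\psi$, the space $\Lambda_\chi$ contains no locally free sheaf. The first claim now follows from Proposition \ref{boundary} by induction on $c_2(\chi)$.
\end{proof}

\subsection{The decomposition theorem}

Let $\cK_\chi=R\pi_{\chi*}\KK$. By the decomposition theorem \cite{BBD}, applied with complex coefficients and then extended to $\KK$, we can choose isomorphisms
\begin{equation}\label{dec}
\cK_\chi\cong\bigoplus_\sigma\sigma\otimes L_{\sigma,\chi},\qquad L_{\sigma,\chi}=\bigoplus_j\Hom(\sigma,{}^pH^j\cK_\chi)[-j].
\end{equation}
Here $\sigma$ runs through the simple perverse sheaves on $Q_\bv$. We forget the cohomological grading of $L_{\sigma,\chi}$ and put $L_\sigma=\bigoplus_\chi L_{\sigma,\chi}$.

We use the following facts about correspondences \cite[Sect.~8.6]{CG}. A homology class on $\M_\chi\times_{Q_\bv}\M_{\chi'}$ defines an element of $\bigoplus_j\Hom(\cK_\chi,\cK_{\chi'}[j])$. This element acts by convolution on $H^*(Q_\bv,\cK_\chi)=H^*(\M_\chi)$, and on the costalks $H^*(i_t^!\cK_\chi)=H_*(\pi_\chi^{-1}(t))$. Verdier duality exchanges it with the element defined by the transposed class. This applies to the components (\ref{local}) and to multiplication by cohomology classes. Through perverse cohomology, all these operators act on each $L_\sigma$.

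In terms of (\ref{dec}), such an operator lies in
\[
\bigoplus_{\sigma,\sigma',j}\Ext^j(\sigma,\sigma')\otimes\Hom(L_{\sigma,\chi},L_{\sigma',\chi'}).
\]
Only $j\geq0$ occurs. The part with $j=0$ has $\sigma=\sigma'$ and is the action on $L_\sigma$. Therefore the operators preserve the decreasing filtrations by $j$ of
\begin{equation}\label{filtration}
\cH_\bv=\bigoplus_{j,\sigma}H^j(Q_\bv,\sigma)\otimes L_\sigma,\qquad
\bigoplus_\chi H_*(\pi_\chi^{-1}(t))=\bigoplus_{j,\sigma}H^j(i_t^!\sigma)\otimes L_\sigma,
\end{equation}
and on the graded pieces they act through the $L_\sigma$.

\begin{proposition}\label{simple}
We have $L_\sigma\neq0$ if and only if $\sigma=\IC(Q_\psi)$ for a reflexive $\psi$ of type $\bv$. In this case $L_\sigma$ is a simple $\W$-module, isomorphic to $L(\psi)$.
\end{proposition}
\begin{proof}
For reflexive $\psi$, the map $\M_\psi\to Q_\psi$ is birational. So $\IC(Q_\psi)$ occurs in $\cK_\psi$.

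Conversely, suppose $L_\sigma\neq0$. Let $X$ be the support of $\sigma$, let $d=\dim X$, and let $t\in X$ be very general. Say $t\in Q^\circ_\psi$. Only countably many $\sigma'$ occur in (\ref{dec}), so we may assume the following. If the support of $\sigma'$ contains $t$, then it contains $X$. If it equals $X$, then $i_t^!\sigma'$ is non-zero and lies in degree $d$. If it is strictly larger, then $i_t^!\sigma'$ lies in degrees $>d$, by the cosupport condition for intersection complexes.

By (\ref{filtration}), $L_\sigma$ is then a quotient of $\bigoplus_\chi H_*(\pi_\chi^{-1}(t))$, compatibly with all operators. By Proposition \ref{fibre}, $L_{\sigma,\psi}$ is one-dimensional and generates $L_\sigma$ under the components of the $\se_k^i$. In particular $\sigma$ occurs in $\cK_\psi$. The stalk of $\cK_\psi$ at $t$ is one-dimensional, and both $\sigma$ and $\IC(Q_\psi)$ have non-zero stalk at $t$. Hence $\sigma=\IC(Q_\psi)$. Since $H^*(Q_\bv,\sigma)\neq0$, the space $L_\sigma$ is a subquotient of $\cH_\bv$, and so it is a $\W$-module.

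It remains to prove simplicity. By (\ref{units}), each component of $\se^i_k$ agrees with the transpose of the corresponding component of $\sff^i_k$, up to multiplication by the invertible classes $\nu_\chi^{\pm1}$ on its source and target. So for $\chi\neq\psi$, the space $L_{\sigma,\chi}$ is spanned by the images of these transposes. The sheaf $\sigma$ is Verdier self-dual, and so are the $\cK_\chi$ up to shift. Dualizing, we find that no non-zero vector of $L_{\sigma,\chi}$ with $\chi\neq\psi$ is primary.

A non-zero submodule of $L_\sigma$ contains a non-zero weight vector with $c_2(\chi)$ minimal. This vector is primary. So it spans $L_{\sigma,\psi}$ and generates $L_\sigma$. Thus $L_\sigma$ is simple with highest weight $\psi$.
\end{proof}

\subsection{Main theorem}

\noindent\emph{The configuration space as a fixed component.} Call an integer $N$ \emph{large} if $V^i(N)=\C^r$ for all $i$. Given flags of type $\bv$ and a large $N$, define a torsion free sheaf by
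\[
F^i(a,b)=\begin{cases}0&\text{if }a<N\text{ and }b<N,\\ V^i(a)\cap V^{i+1}(b)&\text{otherwise.}\end{cases}
\]
In the second line one of the two spaces is $\C^r$. So the characteristic function $\chi_N$ of this sheaf does not depend on the flags. Conversely, every sheaf with characteristic function $\chi_N$ has this form, by a dimension count. Hence
\[
\pi_{\chi_N}:\M_{\chi_N}\longrightarrow Q_\bv
\]
is an isomorphism and $\cK_{\chi_N}$ is the constant sheaf. Proposition \ref{simple} gives
\begin{equation}\label{detect}
\dim L(\psi)_{\chi_N}=\begin{cases}1&\text{if }\psi=\psi_\bv,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{cyclic}
For any large $N$, the $\W$-module $\cH_\bv$ is generated by $1\in H^*(\M_{\chi_N})$.
\end{proposition}
\begin{proof}
Let $P$ be the submodule generated by this class. By Proposition \ref{taut}(i), a submodule containing $1\in H^*(\M_\chi)$ contains all of $H^*(\M_\chi)$. So $(\cH_\bv/P)_{\chi_N}=0$. By (\ref{filtration}) and Proposition \ref{simple}, $\cH_\bv$ has finite length with composition factors $L(\psi)$. By (\ref{detect}), $L(\psi_\bv)$ is not a composition factor of $\cH_\bv/P$. Applying (\ref{detect}) again, $P$ contains $H^*(\M_{\chi_{N'}})$ for every large $N'$.

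Now let $\chi$ be of type $\bv$ with $\M_\chi\neq\varnothing$. Take $N'$ so large that on each chart $\chi$ agrees with $\chi_{N'}$ outside the region $a,b<N'$. We show $H^*(\M_\chi)\subset P$ by induction on the sum of the values of $\chi$ in these regions. If the sum is zero, then $\chi=\chi_{N'}$.

Otherwise choose $i$ and a minimal $m$ in the region with $g=\dim F^i(m)>0$. By minimality $G(m)=F^i(m)$. So $\rho_-:Z_{\chi,m}\to\M_\chi$ is a $\PP^{g-1}$-bundle, and $\rho_{-*}(z^{g-1})=1$. By induction, $P$ contains $H^*(\M_{\chi-\delta_m})$. By (\ref{absorb}) for the operators $\sff_k^i$, it contains $1\in H^*(\M_\chi)$.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be a smooth projective toric surface with polarization $H$. Let $r>0$ and $c_1\in H^2(S,\Z)$ satisfy $\gcd(r,c_1\cdot H)=1$. Then $\cH=\bigoplus_\bv\cH_\bv$, where the sum is over the types with first Chern class $c_1$ and $Q_\bv\neq\varnothing$, and the following hold.
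\begin{enumerate}
\item[(i)] $\cH_\bv$ has a decreasing filtration by submodules whose $j$th graded piece, for $|j|\leq\dim Q_\bv$, is
\[
\bigoplus_{\psi\ \mathrm{reflexive\ of\ type}\ \bv}IH^{j+\dim Q_\psi}(Q_\psi)\otimes L(\psi).
\]
In particular, $L(\psi)$ has multiplicity $\dim IH^*(Q_\psi)$ in $\cH$, and different $\cH_\bv$ have no composition factor in common.
\item[(ii)] $\cH_\bv$ has a unique simple quotient and a unique simple submodule. Both are isomorphic to $L(\psi_\bv)$, and
\[
\ch L(\psi_\bv)=q^{c_2(\psi_\bv)}\prod_{k=1}^\infty(1-q^k)^{-rl}.
\]
\item[(iii)] Multiplication by classes pulled back from $Q_\bv$ is an isomorphism of algebras
\[
H^*(Q_\bv,\KK)\stackrel{\cong}{\longrightarrow}\End_\W(\cH_\bv).
\]
The module $\cH_\bv$ is indecomposable. It is simple if and only if $Q_\bv$ is a point.
\item[(iv)] The space of primary vectors in $\cH_n$ is dual to $A_*(\N_n^T)$.
\end{enumerate}
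\end{theorem}
\begin{proof}
(i) Combine (\ref{filtration}) with Proposition \ref{simple}. By Proposition \ref{taut}(ii), the modules $L(\psi)$ are pairwise non-isomorphic.

(ii) Fix a large $N$. The weight space of $\chi_N$ is the local ring $H^*(Q_\bv)$, which is a quotient of $\bS^{\otimes l}$. By Proposition \ref{cyclic}, a submodule is proper if and only if its $\chi_N$-weight space lies in the maximal ideal. So the sum of all proper submodules is proper, and there is a unique simple quotient. It has non-zero $\chi_N$-weight space, so it is $L(\psi_\bv)$ by (\ref{detect}).

Taking orthogonal complements for the Poincar\'e pairing is an inclusion reversing bijection on submodules. Hence there is a unique simple submodule. Its weight spaces are dual to those of the simple quotient, so it is also $L(\psi_\bv)$. For the character, take $t\in Q^\circ_{\psi_\bv}$ general in (\ref{filtration}) and use Proposition \ref{fibre}.

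(iii) The correspondences $Z_{\chi,m}$ lie over $Q_\bv$. By the projection formula, classes pulled back from $Q_\bv$ commute with $\W$. An endomorphism of $\cH_\bv$ preserves weight spaces. By Proposition \ref{cyclic} it is determined by the image of $1\in H^*(\M_{\chi_N})=H^*(Q_\bv)$. So it is multiplication by this image. A module with local endomorphism ring is indecomposable. The last claim follows from (i).

(iv) By adjointness, the primary vectors in $\cH_n$ are dual to $\cH_n/\sum_{i,k}\se^i_k\cH_{n-1}$. The subspace $\sum_{i,k}\se^i_k\cH_{n-1}$ is stable under $\bS^{\otimes l}$, so it is the sum of its weight spaces. By Proposition \ref{taut}(iii), these are the spaces $J_\chi$ for $B=Q_\bv$. By Proposition \ref{boundary} and excision, the quotient is $\bigoplus_{c_2(\chi)=n}A_*(\N_\chi)$.
\end{proof}

\noindent\emph{The generating function.} A reflexive $\psi$ prescribes the relative position of $V^i$ and $V^{i+1}$, which is a double coset in the symmetric group $\mathfrak S_r$. Let $w_i(\psi)$ be its longest element. Let $P_{w,w'}$ denote the Kazhdan--Lusztig polynomials of $\mathfrak S_r$.

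\begin{corollary}\label{positive}
In the setting of Theorem \ref{main},
\[
\sum_n e(\M_n)\,q^n=\sum_{\psi\ \mathrm{reflexive}}\dim IH^*(Q_\psi)\,\ch L(\psi).
\]
For each type $\bv$, the characters are determined by the finite unitriangular system
\[
\sum_{\psi'}\Big(\prod_{i=1}^lP_{w_i(\psi),w_i(\psi')}(1)\Big)\ch L(\psi')=\frac{q^{c_2(\psi)}}{\prod_{k=1}^\infty(1-q^k)^{rl}},
\]
where $\psi,\psi'$ run through the reflexive characteristic functions of type $\bv$.
\end{corollary}
\begin{proof}
The cohomology of $\M_n$ is even, so the first formula follows from Theorem \ref{main}(i). For the second, take stalks of (\ref{dec}) at $t\in Q_\psi^\circ$ and use Proposition \ref{fibre}. It remains to compute the stalks of $\IC(Q_{\psi'})$.

Let $\mathrm{Fl}_i$ be the flag variety containing $V^i$. We claim that
\[
\mathrm{GL}(r,\C)^l\times R_\bv\longrightarrow\prod_{i=1}^l(\mathrm{Fl}_i\times\mathrm{Fl}_{i+1}),\qquad(g,V)\longmapsto(g_iV^i,g_iV^{i+1})_i,
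\]
is smooth. By equivariance it suffices to check this at $g=1$. The cotangent space of $\mathrm{Fl}_i$ is the space $\mathfrak n_i$ of endomorphisms $\xi$ with $\xi V^i(a)\subset V^i(a-1)$ for all $a$. A covector $(\xi_i,\xi_i')_i\in\bigoplus_i(\mathfrak n_i\oplus\mathfrak n_{i+1})$ pulls back to zero exactly when $\xi_i+\xi_i'=0$ and $\xi_i+\xi'_{i-1}=0$ for all $i$. Then all $\xi_i$ equal a single nilpotent endomorphism which preserves all the flags. It vanishes by stability, and this proves the claim.

Thus, up to smooth pull-back and shift, $\IC(Q_{\psi'})$ is the exterior product of the intersection complexes of $\mathrm{GL}(r,\C)$-orbit closures in $\mathrm{Fl}_i\times\mathrm{Fl}_{i+1}$. Their stalks have total dimension $P_{w_i(\psi),w_i(\psi')}(1)$ \cite{KL}.
\end{proof}

Character formulae of Kazhdan--Lusztig type for simple modules over W-algebras are due to Arakawa \cite{Ara}. The new information in Corollary \ref{positive} lies in the multiplicities.

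\section{Examples}

For $r=1$ there is a single type and $Q_\bv$ is a point. So $\cH$ is simple with character $\prod_k(1-q^k)^{-l}$, in agreement with \cite{Nak1,Gro}. For $r=2$, a type is given by the distances $v_i\geq0$ between the two jumps of $V^i$. The space $Q_\bv$ parametrizes stable configurations of points on $\PP^1$ with weights $(H\cdot D_i)v_i$.

\subsection{Rank 2 on $\PP^2$}

Let $c_1$ be the hyperplane class. By \cite[Sect.~4.1.1]{Koo2}, the types with $Q_\bv\neq\varnothing$ are the triples of positive integers with odd sum which satisfy the strict triangle inequalities. Each $Q_\bv$ is a point, and
\[
c_2(\psi_\bv)=\frac14+\frac12\sum_{i<j}v_iv_j-\frac14\sum_iv_i^2 .
\]
Klyachko \cite{Kly1} showed that the number of such triples with $c_2(\psi_\bv)=n$ is $3\mathrm H(4n-1)$, where $\mathrm H$ is the Hurwitz class number. Theorem \ref{main} gives the following.

\begin{corollary}
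For $S=\PP^2$, $r=2$ and $c_1$ the hyperplane class, $\cH$ is a direct sum of pairwise non-isomorphic simple modules. Exactly $3\mathrm H(4n-1)$ of them have their highest weight vector in $\cH_n$, and each of these has character $q^n\prod_k(1-q^k)^{-6}$. The space of primary vectors in $\cH_n$ has dimension $3\mathrm H(4n-1)$.
\end{corollary}

\noindent\emph{Comparison with earlier work.} Taking characters recovers Klyachko's formula. Its two factors now have a meaning: the infinite product is an irreducible character, and the mock modular series of class numbers counts primary vectors.

\subsection{Rank 2 on $\FF_a$}

Let $S$ be a Hirzebruch surface, so $l=4$. If some $v_i$ vanishes, then $Q_\bv$ is a point and $\cH_\bv$ is simple. Otherwise the cross-ratio identifies $Q_\bv$ with $\PP^1$. At each of the values $0,1,\infty$ exactly two of the four points coincide. For one of these values, the two points belong to opposite divisors. For the other two they belong to adjacent divisors, which gives reflexive functions $\psi',\psi''$ with $Q_{\psi'}$ and $Q_{\psi''}$ points. So $\cH_\bv$ has length four, with layers
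\begin{equation}\label{diamond}
\begin{array}{c}L(\psi_\bv)\\ L(\psi')\oplus L(\psi'')\\ L(\psi_\bv)\end{array}
\end{equation}
and endomorphism algebra $\KK[h]/(h^2)$. If $\psi'$ corresponds to the collision of the points $i$ and $i+1$, then $c_2(\psi_\bv)=c_2(\psi')+v_iv_{i+1}$ by \cite[Sect.~3.1]{Koo2}. Corollary \ref{positive} gives
\[
\ch L(\psi')=\frac{q^{c_2(\psi')}(1-q^{v_iv_{i+1}})}{\prod_{k=1}^\infty(1-q^k)^8}.
\]

\noindent\emph{Comparison with earlier work.} In \cite[Sect.~4.1.2]{Koo2}, configurations of four distinct points contribute $-1$ and the collision of opposite points contributes $+1$. These terms cancel, so the generic bundle of type $\bv$ leaves no trace in the generating function. Nevertheless it determines both the head and the socle of $\cH_\bv$.

\subsection{Wall-crossing}

The algebra $\W$ does not depend on the polarization, so we can compare the modules for two polarizations $H,H'$, in any rank and on any $S$. We assume both satisfy the coprimality condition. In this subsection primes refer to $H'$. Modules of different types have no weight in common, so there are no non-zero maps between them. For equal types, all maps come from the configuration spaces.

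\begin{proposition}\label{wall}
Suppose $Q_\bv$ and $Q'_\bv$ are non-empty, and let $N$ be large. Restriction to the weight space of $\chi_N$ is an isomorphism
\[
\Hom_\W(\cH_\bv,\cH'_\bv)\cong\Hom_{\bS^{\otimes l}}\big(H^*(Q_\bv),H^*(Q'_\bv)\big).
\]
In particular, $\cH_\bv\cong\cH'_\bv$ if and only if the tautological classes satisfy the same relations on $Q_\bv$ and $Q'_\bv$.
\end{proposition}
\begin{proof}
The map is injective by Proposition \ref{cyclic}. Let $\gamma$ be an element of the right hand side.

Evaluate all elements of $\bS^{\otimes l}$ simultaneously on $\M_n$ and $\M'_n$, for each $n$, and project to $\cH_\bv\oplus\cH'_\bv$. By (\ref{residue}), the resulting pairs span a submodule $P$. Its $\chi_N$-weight space is $\bS^{\otimes l}\cdot(1,1)$. The class $\gamma(1)\in H^*(Q'_\bv)$ is an endomorphism of $\cH'_\bv$, so $\Gamma=(\mathrm{id}\oplus\gamma(1))P$ is again a submodule. Its $\chi_N$-weight space is the graph of $\gamma$.

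By Proposition \ref{cyclic}, $\Gamma$ surjects onto $\cH_\bv$. The submodule $\Gamma\cap\cH'_\bv$ has zero $\chi_N$-weight space. It therefore does not contain the unique simple submodule of $\cH'_\bv$, and so it is zero. Hence $\Gamma$ is the graph of a homomorphism extending $\gamma$.
\end{proof}

\subsection{Rank 3 on $\PP^2$}

Let $c_1$ be plus or minus the hyperplane class. If one of the three flags is not complete, then $Q_\bv$ is a point and $\cH_\bv$ is simple. For complete flags, $Q_\bv$ is a smooth unirational curve, so $Q_\bv\cong\PP^1$. In the list of \cite[Sect.~4.2]{Koo2}, the open subset $Q^\circ_{\psi_\bv}$ consists of incidence space 1, of Euler characteristic $-1$, and exactly one of the incidence spaces 2 and 3, which is a point. So its complement consists of two points. They have different characteristic functions by Proposition \ref{taut}(iii). Hence $\cH_\bv$ again has the shape (\ref{diamond}).

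For complete flags in rank $r$ on $\PP^2$ we have $\dim Q_\bv=\frac12(r-1)(r-2)$. So the lengths of these indecomposable summands are unbounded as $r$ grows.

\end{document}
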